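\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,total={426pt,674pt}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{A sharp P\'olya--Szeg\H{o} principle of second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Schwarz rearrangement of any $u\in W_0^{2,p}(\Omega)$ lies pointwise below a clamped radial function, defined on the ball of the same volume, whose Hessian has no larger $L^p$ norm than that of $u$. This holds for $1<p<\infty$ in dimension two and for $2\le p<\infty$ in dimension three, with no sign condition on $u$. In that range, balls are therefore optimal for all the inequalities $\|u\|_q\le C\|D^2u\|_p$ at once. An integrated form of the principle holds in every dimension and for every $p$, and shows that balls are always optimal when $q=1$.
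\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open set, and let $B=B_R$ be the centred ball of the same volume. The basic estimates in $W_0^{2,p}(\Omega)$ are the Poincar\'e--Sobolev inequalities $\|u\|_q\le C\|D^2u\|_p$, where $|D^2u|^2=\sum_{i,j}(\partial_{ij}u)^2$. The best constant is the inverse of
\begin{equation}\label{eq:Lambda}
\Lambda_{p,q}(\Omega):=\inf_{u\in W_0^{2,p}(\Omega)\setminus\{0\}}\frac{\|D^2u\|_{L^p(\Omega)}}{\|u\|_{L^q(\Omega)}}.
\end{equation}
In particular, $\Lambda_{p,p}(\Omega)^p$ is the first clamped eigenvalue of $u\mapsto\dv\dv(|D^2u|^{p-2}D^2u)$. Since $\|D^2u\|_2=\|\Delta u\|_2$ on $W_0^{2,2}(\Omega)$, the case $p=q=2$ is the vibrating clamped plate.

For inequalities of first order, the P\'olya--Szeg\H{o} principle shows in one stroke that the ball is the extremal domain, whatever the norm placed on $u$. At second order this argument is not available, since the Schwarz rearrangement $u^*$ of $|u|$ is in general neither in $W^{2,p}$ nor clamped. Cianchi~\cite{cianchi} found a substitute which reduces second-order Sobolev inequalities to one-dimensional ones, but it does not identify the extremal domain. Talenti's comparison theorem~\cite{talenti76,talenti81} gives a sharp substitute for $\|\Delta u\|_p$, but only when $u$ has one sign.

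The optimality of the ball has thus been established problem by problem. For $p=q=2$ it is Rayleigh's conjecture, solved by Nadirashvili~\cite{nadirashvili} for $d=2$ and by Ashbaugh and Benguria~\cite{AB} for $d=3$. Proofs for $d=4,5$ have just been given by Suragan~\cite{suragan} and by Dai, Sun and Zhang~\cite{DSZ45}, who also treat $d\ge6$~\cite{DSZ6}. The case $p=2$, $q=1$ is due to Ashbaugh, Bucur, Laugesen and Leylekian in the plane and to He in higher dimension; see~\cite{mortazavi} for these references and another proof. In the plane, and with $\Delta u$ in place of $D^2u$, Leylekian~\cite{leylekian} treated all $1<p=q<\infty$, and Bucur and Laugesen~\cite{BL1,BL2} all $p$ and $q$. The latter also settled $q=\infty$ in every dimension.

Our main result is a symmetrisation principle which is sharp, pointwise, and valid for functions of any sign. It holds under the assumption
\begin{equation}\label{eq:range}
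d=2\ \text{ and }\ 1<p<\infty,\qquad\text{or}\qquad d=3\ \text{ and }\ 2\le p<\infty.
\end{equation}

\begin{theorem}\label{thm:PS}
Assume~\eqref{eq:range}. For every $u\in W_0^{2,p}(\Omega)$ there is a radial nonincreasing $v\in W_0^{2,p}(B)$ such that
\[
v\ge u^*\ \text{ in }B\qquad\text{and}\qquad\int_B|D^2v|^p\le\int_\Omega|D^2u|^p.
\]
\end{theorem}

The ball is then extremal for every rearrangement-invariant norm of $u$. For Lebesgue norms we also treat the case of equality.

\begin{theorem}\label{thm:FK}
Assume~\eqref{eq:range}. Then $\Lambda_{p,q}(\Omega)\ge\Lambda_{p,q}(B)$ for all $1\le q\le\infty$. If equality holds for some $q<\infty$, then $\Omega$ is a ball up to a set of measure zero.
\end{theorem}

The theorems of Nadirashvili and of Ashbaugh and Benguria are the case $p=q=2$, which is obtained here without Bessel functions. To our knowledge, Theorem~\ref{thm:PS} is new even for $p=2$, where it has the following consequences.

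\begin{corollary}\label{cor:plate}
Let $d=3$. For every $1\le q\le\infty$, the infimum of $\|\Delta u\|_2/\|u\|_q$ over $H_0^2(\Omega)$ is at least the infimum over $H^2_0(B)$. Moreover, if $f\in L^1(\Omega)$ has any sign, and if $u\in H_0^2(\Omega)$ and $U\in H_0^2(B)$ solve $\Delta^2u=f$ and $\Delta^2U=f^*$, then $\int_\Omega fu\le\int_Bf^*U$.
\end{corollary}

The first assertion proves the conjecture of Bucur and Laugesen~\cite[Conjecture~3]{BL2} for the $L^2$ norm of the Laplacian in dimension three. It was known for $q=1,2,\infty$. The second assertion was obtained by Ibrahim for planar domains and for nonnegative loads (see the account in~\cite{mortazavi}).

Outside the range~\eqref{eq:range}, we prove the comparison in an integrated form. Set
\[
\ell:=\min\{p,2\},\qquad\vartheta:=\max\{d-1-\ell,0\},
\]
so that $\vartheta=0$ exactly when~\eqref{eq:range} holds. For a radial $w\in W_0^{1,p}(B)$, identified with its profile, let
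\begin{equation}\label{eq:T}
Tw(r):=-\int_r^Rs^\vartheta w'(s)\,ds=r^\vartheta w(r)+\vartheta\int_r^Rs^{\vartheta-1}w(s)\,ds.
\end{equation}

\begin{theorem}\label{thm:alld}
Let $d\ge2$ and $1<p<\infty$. For every $u\in W_0^{2,p}(\Omega)$ there is a radial nonincreasing $v\in W_0^{2,p}(B)$ with $\|D^2v\|_p\le\|D^2u\|_p$ and $Tv\ge Tu^*$ in $B$. It satisfies
\begin{equation}\label{eq:lorentz}
\int_B\frac{u^*}{|x|^{\alpha}}\le\int_B\frac{v}{|x|^{\alpha}}\qquad\text{whenever }0\le\alpha\le1+\ell\text{ and }\alpha<d.
\end{equation}
Furthermore, $\Lambda_{p,1}(\Omega)\ge\Lambda_{p,1}(B)$ for all $d\ge2$ and $1\le p<\infty$.
\end{theorem}

Up to a constant factor, the left-hand side of~\eqref{eq:lorentz} is the norm of $u$ in the Lorentz space $L^{d/(d-\alpha),1}$. Balls are thus optimal for these embeddings too.

The known proofs of Rayleigh's conjecture follow one of two routes. The first symmetrises the Poisson equation on $\{u>0\}$ and $\{u<0\}$~\cite{talenti81,nadirashvili,AB,leylekian,BL2}. The second applies the isoperimetric inequality to a function of $|u|$ and $|\nabla u|$, built from the explicit extremal of the ball~\cite{suragan,DSZ45,DSZ6}. We share with the second route the use of $|\nabla u|$, which does not see changes of sign. However, we work only with the level sets of $|u|$, and we need no formula for the extremal.

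Each level set carries three inequalities, all of which are equalities for radial decreasing functions once the signs are chosen correctly. Inside the level set, Talenti's argument bounds the Laplacian from below. On the level set, the volumetric Minkowski inequality~\cite{AFM} bounds the tangential part of the Hessian; curvature inequalities of this type were used for Hessian integrals by Tso~\cite{tso} and Trudinger~\cite{trudinger}. The third inequality bounds $|\nabla|\nabla u||$ outside the level set, and is the main new ingredient. To prove it, we write the isoperimetric inequality in dual form, as in the max-flow min-cut theorem~\cite{strang}, and follow the running maximum of $|u|$ along the resulting flow (Lemma~\ref{lem:flow} in the Appendix). The three inequalities add up to a sharp bound as soon as the radial bending moment of the loaded ball is monotone. Under~\eqref{eq:range}, this turns out to be true for every nonnegative radial load, and duality then produces $v$.

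\medskip
\noindent\textbf{Note.} For $p\ne2$, the sharp inequalities for $\|D^2u\|_p$ and for $\|\Delta u\|_p$ are different problems. We do not settle the second one, which is the subject of~\cite{leylekian,BL2}, when $d\ge3$ and $p\ne2$. We also do not know whether Theorem~\ref{thm:PS} holds outside~\eqref{eq:range}. Remark~\ref{rem:limit} shows where the proof stops.

\section{Proofs}

The dimension $d\ge2$ is arbitrary throughout. We write $S(r)$ for the perimeter of $B_r$, and $A_\pm=\max\{\pm A,0\}$. Integrals over level sets are taken with respect to surface measure.

For $0<r_0\le R$, let
\[
\kappa(r):=\frac{d-1}{\min\{r,r_0\}}.
\]
We call $r_0$ \emph{admissible} if $\int_{B_s}\kappa(|x|)\,dx\le\Per(E)$ for every bounded measurable $E$, where $s$ is defined by $|B_s|=|E\cap\Omega|$. Since $\int_{B_s}(d-1)/|x|\,dx=S(s)$, the isoperimetric inequality shows that $r_0=R$ is admissible. Smaller values will only be used for the case of equality.

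\subsection{Reduction to the level sets}

We shall use the volumetric Minkowski inequality: if $E\subset\R^d$ is a bounded open set with smooth boundary and $|E|=|B_r|$, then
\begin{equation}\label{eq:minkowski}
\int_{\partial E}|H|\ge\frac{d-1}{r}S(r),
\end{equation}
where $H$ is the sum of the principal curvatures. For $d\ge3$, see~\cite{AFM}. For $d=2$, it says that a closed curve has total absolute curvature at least $2\pi$.

Let $u\in C_c^\infty(\Omega)\setminus\{0\}$ and $M:=\max|u|$. For $0<t<M$, define $\rho(t)$ by $|B_{\rho(t)}|=|\{|u|>t\}|$. By Ryff's theorem~\cite{ryff}, there is a measurable map $\xi:\Omega\to(0,R)$ with
\[
|\{\xi<r\}|=|B_r|\quad(0<r<R),\qquad|u|=u^*\circ\xi\quad\text{a.e.}
\]
Recall that $\nabla u$ and $D^2u$ vanish a.e.\ on each level set of $|u|$. In particular, $\xi=\rho(|u|)$ a.e.\ on $\{\nabla u\ne0\}$. As $u^*$ is Lipschitz, the coarea formula gives
\begin{equation}\label{eq:coarea}
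\int_BF(|x|)\,|\nabla u^*|=\int_0^M(FS)(\rho(t))\,dt\qquad\text{for Borel }F\ge0.
\end{equation}

\begin{proposition}\label{prop:linear}
Let $A\in C^1([0,R])$ be nondecreasing, with $A(0)\le0\le A(R)$. Let $b\in C([0,R])$ satisfy $b\ge A_-$, and set
\begin{equation}\label{eq:m}
m:=A'+\frac{d-1}{r}(A+b).
\end{equation}
If $r_0$ is admissible, then
\[
\int_B\Big[m+A_+\Big(\kappa-\frac{d-1}{r}\Big)\Big]|\nabla u^*|\le\int_\Omega\sqrt{A(\xi)^2+(d-1)b(\xi)^2}\;|D^2u|.
\]
\end{proposition}

\begin{proof}
Where $\nabla u\ne0$, put $\nu:=\nabla u/|\nabla u|$ and
\[
\mathcal N:=|D^2u\,\nu|=\big|\nabla|\nabla u|\big|,\qquad\mathcal T:=|\Delta u-\nu\cdot D^2u\,\nu|.
\]
Elsewhere put $\mathcal N=\mathcal T=0$. Then, almost everywhere,
\begin{equation}\label{eq:algebra}
|\Delta u|\le\mathcal N+\mathcal T,\qquad\mathcal N^2+\frac{\mathcal T^2}{d-1}\le|D^2u|^2.
\end{equation}
Almost every $t\in(0,M)$ is a regular value of $|u|$ at which $\rho$ is differentiable and
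\begin{equation}\label{eq:volume}
0<\int_{\{|u|=t\}}\frac1{|\nabla u|}\le S(\rho(t))\,|\rho'(t)|.
\end{equation}

\emph{On the level sets.} The mean curvature of $\{|u|=t\}$ has modulus $\mathcal T/|\nabla u|$. By the coarea formula, \eqref{eq:minkowski} and~\eqref{eq:coarea},
\begin{equation}\label{eq:on}
\int_\Omega(b-A_-)(\xi)\,\mathcal T\ge\int_B\frac{d-1}{r}(b-A_-)|\nabla u^*|.
\end{equation}

\emph{Inside the level sets.} Let $I(r):=-\int_{\{\xi<r\}}\sgn(u)\Delta u$. The divergence theorem, the Cauchy--Schwarz and isoperimetric inequalities, and~\eqref{eq:volume} give, for a.e.\ $t$,
\begin{equation}\label{eq:inside}
I(\rho(t))=\int_{\{|u|=t\}}|\nabla u|\ge\frac{S(\rho(t))}{|\rho'(t)|}.
\end{equation}

\emph{Outside the level sets.} Let $k:=\kappa(\xi)$ in $\Omega$ and $k:=0$ elsewhere. Since $\kappa$ is nonincreasing and $r_0$ is admissible, $\int_Ek\le\Per(E)$ for every bounded $E$. Let $e$ be the function given by Lemma~\ref{lem:flow}, so that $0\le e\le|\nabla u|$. By~\eqref{eq:flow1} and the coarea formula, for a.e.\ $t$,
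\begin{equation}\label{eq:flux}
\int_{\{|u|=t\}}\frac{e}{|\nabla u|}\ge\int_{\{|u|>t\}}k=\int_{B_{\rho(t)}}\kappa\ge S(\rho(t)).
\end{equation}
A first consequence is that
\begin{equation}\label{eq:curv}
\int_\Omega A_+(\xi)\,ke\ge\int_BA_+\kappa\,|\nabla u^*|.
\end{equation}
Next, $e^2/|\nabla u|\le e$. Hence~\eqref{eq:flux}, the Cauchy--Schwarz inequality and~\eqref{eq:volume} give
\[
S(\rho(t))^2\le S(\rho(t))\,|\rho'(t)|\int_{\{|u|=t\}}e.
\]
Let $O(r):=\int_{\{\xi>r\}}(\mathcal N-ke)$. Take a Lebesgue point $t$ of $s\mapsto\int_{\{|u|=s\}}e$, and let $\varphi$ in~\eqref{eq:flow2} run through mollifications of the indicator function of $(-\infty,t)$. We find, for a.e.\ $t$,
\begin{equation}\label{eq:outside}
O(\rho(t))\ge\int_{\{|u|=t\}}e\ge\frac{S(\rho(t))}{|\rho'(t)|}.
\end{equation}

\emph{Summation.} The integrands defining $I$ and $O$ vanish a.e.\ on each level set of $|u|$. Thus $I(r)$ and $O(r)$ are the integrals over $\{|u|>t\}$ and $\{|u|<t\}$ with $t=u^*(r)$, and they depend continuously on $t\in[0,M]$. By~\eqref{eq:inside} and~\eqref{eq:outside}, they are nonnegative for every $r$.

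Choose $r_1\in[0,R]$ with $A(r_1)=0$. Let $G:=A'I$ on $(0,r_1]$ and $G:=A'O$ on $(r_1,R)$. Then $G\ge0$, and Fubini's theorem gives
\[
\int_\Omega\Big(-A_-(\xi)\sgn(u)\Delta u+A_+(\xi)(\mathcal N-ke)\Big)=\int_0^RG(r)\,dr.
\]
Since $\rho$ is monotone, \eqref{eq:inside}, \eqref{eq:outside} and~\eqref{eq:coarea} show that
\[
\int_0^RG(r)\,dr\ge\int_0^MG(\rho(t))\,|\rho'(t)|\,dt\ge\int_BA'\,|\nabla u^*|.
\]
Adding~\eqref{eq:on} and~\eqref{eq:curv}, we obtain
\[
\int_B\Big[m+A_+\Big(\kappa-\frac{d-1}{r}\Big)\Big]|\nabla u^*|\le\int_\Omega\Big(A_-(\xi)|\Delta u|+A_+(\xi)\mathcal N+(b-A_-)(\xi)\mathcal T\Big).
\]
By~\eqref{eq:algebra}, the last integrand is at most $|A(\xi)|\mathcal N+b(\xi)\mathcal T$, and hence at most $\sqrt{A(\xi)^2+(d-1)b(\xi)^2}\,|D^2u|$.
\end{proof}

\subsection{Monotonicity of the radial bending moment}

We will take for $A$ and $-b$ the radial and tangential bending moments of a loaded ball, for which~\eqref{eq:m} is the equation of equilibrium. To avoid any degeneracy, we replace $t^p$ by the convex function
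\[
\Phi(t)=\Phi_\varepsilon(t):=(\varepsilon+t^2)^{p/2}+\varepsilon t^2\ge t^p,\qquad\varepsilon>0,
\]
and we set
\[
\lambda(t):=\frac{\Phi'(t)}{t}=p(\varepsilon+t^2)^{p/2-1}+2\varepsilon,\qquad\mu(t):=\frac{\lambda'(t)}{t}=p(p-2)(\varepsilon+t^2)^{p/2-2}.
\]

\begin{proposition}\label{prop:radial}
Let $m\in C^\infty([0,R])$ vanish near $0$, and assume that $r^\ell m(r)$ is nondecreasing. There is a radial nonincreasing $v\in C^\infty(\overline B)$, with $v(R)=v'(R)=0$, such that
\[
A:=\lambda(|D^2v|)\,v'',\qquad b:=-\lambda(|D^2v|)\,\frac{v'}{r}
\]
satisfy~\eqref{eq:m} and all the assumptions of Proposition~\ref{prop:linear}.
\end{proposition}

\begin{proof}
Write $z=v''$ and $h=-v'/r$. Then $A=\lambda z$ and $b=\lambda h$, where $\lambda$ and $\mu$ are evaluated at $t=(z^2+(d-1)h^2)^{1/2}$. At fixed $h$ we have $\partial A/\partial z=\lambda+\mu z^2\ge2\varepsilon$. Therefore $z$ and $b$ are smooth functions of $(A,h)\in\R^2$. Denoting their partial derivatives by subscripts, we have $z_A>0$ and
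\[
b_h=\lambda+(d-1)\mu h^2-\frac{(d-1)\mu^2z^2h^2}{\lambda+\mu z^2}=\lambda K,\qquad K:=\frac{\lambda+\mu t^2}{\lambda+\mu z^2}.
\]
If $p\ge2$, then $\mu\ge0$ and $K\ge1$. If $p<2$, then $(p-2)\lambda\le\mu t^2\le\mu z^2\le0$, and $K\ge p-1$. In both cases,
\begin{equation}\label{eq:K}
K\ge\ell-1.
\end{equation}

Let a dot stand for $r\frac{d}{dr}$. We have to solve
\begin{equation}\label{eq:system}
\dot h=-(z+h),\qquad\dot A=rm-(d-1)(A+b),
\end{equation}
where $A+b=\lambda(z+h)$. Given $h_0\in\R$, take the solution with $h=h_0$ and $z=-h_0$ near $r=0$, continued to its maximal interval in $[0,R]$. Set $W:=\dot A$. Since $\dot b=b_AW-K(A+b)$ and $(d-1)(A+b)=rm-W$, differentiating the second equation gives
\[
\dot W+\big[(d-1)(1+b_A)+K\big]W=r(rm)'+Krm.
\]
Note that $m\ge0$. By~\eqref{eq:K}, the right-hand side is at least $r^{2-\ell}(r^\ell m)'\ge0$. As $W=0$ near the origin, it follows that $W\ge0$. In turn, $y:=z+h$ vanishes near the origin and satisfies
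\[
\dot y+(1+z_h)y=z_AW\ge0,
\]
so that $y\ge0$. Thus $0\le(d-1)\lambda y\le rm$, and~\eqref{eq:system} yields
\[
0\le A'\le m,\qquad0\le-h'\le\frac{m}{2\varepsilon(d-1)}.
\]
The solution therefore exists on $[0,R]$, and $h_0-C\le h(R)\le h_0$ with $C$ independent of $h_0$. By continuous dependence, we can choose $h_0$ so that $h(R)=0$. Then $h\ge0$, and $v(r):=\int_r^Rsh(s)\,ds$ is smooth, nonincreasing and clamped, with $v''=z$. Finally, $b\ge0$ and $A+b\ge0$, while $A(0)=-b(0)\le0$ and $A(R)=A(R)+b(R)\ge0$.
\end{proof}

\begin{remark}\label{rem:limit}
A radial load $g\ge0$ corresponds to $m(r)=S(r)^{-1}\int_{B_r}g$. The function $r^\ell m$ is nondecreasing for all such loads exactly when $\ell\ge d-1$, and this is the only source of~\eqref{eq:range}. For $p=2$, $d\ge3$ and a point load at the centre of the unit ball, $v''$ is a positive multiple of $1+(d-3)r^{2-d}$. It is constant when $d=3$, and decreasing when $d\ge4$.
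\end{remark}

\subsection{Comparison with the loaded ball}

\begin{proposition}\label{prop:comparison}
Let $m$, $v$ and $A$ be as in Proposition~\ref{prop:radial}, and let $r_0$ be admissible. For every $u\in C_c^\infty(\Omega)\setminus\{0\}$,
\begin{equation}\label{eq:comparison}
\int_\Omega\Phi(|D^2u|)-\int_Bm|\nabla u^*|\ge\int_B\Phi(|D^2v|)-\int_Bm|\nabla v|+\int_BA_+\Big(\kappa-\frac{d-1}{r}\Big)|\nabla u^*|.
\end{equation}
The last term is nonnegative.
\end{proposition}

\begin{proof}
Let $\tau(r):=|D^2v|(r)$, so that $\sqrt{A^2+(d-1)b^2}=\Phi'(\tau)$. Multiply~\eqref{eq:m} by $-v'S$ and integrate by parts. As $v'(R)=0$, this gives
\[
\int_Bm|\nabla v|=\int_B\Big(Av''-(d-1)b\,\frac{v'}r\Big)=\int_B\Phi'(\tau)\tau.
\]
By convexity,
\[
\Phi(|D^2u|)\ge\Phi(\tau(\xi))-\Phi'(\tau(\xi))\tau(\xi)+\Phi'(\tau(\xi))|D^2u|.
\]
We integrate this inequality over $\Omega$. Since $\xi$ has the same distribution as $|x|$ on $B$, the first two terms on the right contribute $\int_B\Phi(|D^2v|)-\int_Bm|\nabla v|$. Proposition~\ref{prop:linear} bounds the third one from below.
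\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorems~\ref{thm:PS} and~\ref{thm:alld}]
Let $\mathcal K$ be the set of radial nonincreasing $w\in W_0^{2,p}(B)$ with $\|D^2w\|_p\le1$. It is convex and weakly compact. Take a radial $g\in C_c^\infty(B\setminus\{0\})$ with $g\ge0$, and set
\[
m(r):=\frac{r^\vartheta}{S(r)}\int_{B_r}g,\qquad N_g:=\sup_{w\in\mathcal K}\int_Bg\,Tw.
\]
By Fubini's theorem, $\int_Bg\,Tw=\int_Bm|\nabla w|$ for radial nonincreasing $w$. Moreover $r^\ell m$ is nondecreasing, because $\ell+\vartheta\ge d-1$.

Let $u\in C_c^\infty(\Omega)$ satisfy $\|D^2u\|_p=1$, and let $s>0$. Proposition~\ref{prop:comparison}, applied to $su$, gives
\[
s\int_Bg\,Tu^*-\int_\Omega\Phi_\varepsilon(s|D^2u|)\le\int_Bg\,Tv-\|D^2v\|_p^p\le\sup_{\sigma\ge0}\,(\sigma N_g-\sigma^p).
\]
Let $\varepsilon\to0$ and take the supremum over $s$. Since $a\mapsto\sup_{\sigma\ge0}(\sigma a-\sigma^p)$ is strictly increasing on $[0,\infty)$, we get
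\begin{equation}\label{eq:dual}
\int_Bg\,Tu^*\le N_g.
\end{equation}
Rearrangement is continuous in $L^p$. By the second expression in~\eqref{eq:T}, inequality~\eqref{eq:dual} therefore extends to every $u\in W_0^{2,p}(\Omega)$ with $\|D^2u\|_p=1$.

Fix such a $u$. We have $u^*\in W_0^{1,p}(B)$, and $T$ is a bounded linear operator on the radial functions of $W_0^{1,p}(B)$. Let $\mathcal C$ be the set of radial $f\in L^p(B)$ such that $f\le Tw$ for some $w\in\mathcal K$. It is convex, and it is closed because $\mathcal K$ is weakly compact. If $Tu^*\notin\mathcal C$, the Hahn--Banach theorem gives a radial $g\in L^{p'}(B)$ with
\[
\int_Bg\,Tu^*>\sup_{f\in\mathcal C}\int_Bgf\ge\sup_{w\in\mathcal K}\int_Bg\,Tw.
\]
The middle term is finite, which forces $g\ge0$. As $T\mathcal K$ is bounded in $L^p$, the strict inequality between the outer terms persists for a nonnegative radial approximation of $g$ in $C_c^\infty(B\setminus\{0\})$. This contradicts~\eqref{eq:dual}. Hence $Tu^*\le Tv$ for some $v\in\mathcal K$. By homogeneity, the first assertion of Theorem~\ref{thm:alld} follows. Under~\eqref{eq:range} the operator $T$ is the identity, and this is Theorem~\ref{thm:PS}.

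Let now $\alpha$ be as in~\eqref{eq:lorentz}, and put $a:=d-\alpha$, so that $a>0$ and $a\ge\vartheta$. For radial nonincreasing $w\in W^{1,p}_0(B)$,
\[
a\int_0^Rr^{a-1}w\,dr=\int_0^Rr^a|w'|\,dr=
\begin{cases}
(a-\vartheta)\int_0^Rr^{a-\vartheta-1}\,Tw\,dr&\text{if }a>\vartheta,\\
Tw(0^+)&\text{if }a=\vartheta.
\end{cases}
\]
This proves~\eqref{eq:lorentz}. The choice $\alpha=0$ gives $\Lambda_{p,1}(\Omega)\ge\Lambda_{p,1}(B)$ for $p>1$. Finally, for $u\in C_c^\infty(\Omega)$, this inequality and H\"older's inequality on $B$ give
\[
\|D^2u\|_p\ge|B|^{1/p-1}\Lambda_{1,1}(B)\|u\|_1,
\]
and the case $p=1$ follows on letting $p\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
The inequality is immediate from Theorem~\ref{thm:PS}. Assume that equality holds for some $q<\infty$. Since $p>d/2$, the space $W_0^{2,p}(\Omega)$ embeds compactly into $C(\overline\Omega)$. Thus~\eqref{eq:Lambda} has a minimiser $u$, which we normalise by $\|D^2u\|_p=1$. The function $v$ of Theorem~\ref{thm:PS} is then a minimiser on $B$, with $\|D^2v\|_p=1$ and $\|v\|_q=\|u^*\|_q$. Hence $v=u^*$.

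Set $g:=p\,v^{q-1}/\int_Bv^q$ and $J(w):=\|D^2w\|_p^p-\int_Bgw$. By H\"older's inequality and the minimality of $v$,
\begin{equation}\label{eq:holder}
\int_Bgw\le p\|D^2w\|_p\qquad\text{for all }w\in W_0^{2,p}(B).
\end{equation}
In particular $J\ge1-p=J(v)$. Choose $\varepsilon_j\to0$ and nonnegative radial $g_j\in C_c^\infty(B\setminus\{0\})$ converging to $g$ in $L^1$. Let $v_j$ and $A_j$ be given by Proposition~\ref{prop:radial} for $\varepsilon=\varepsilon_j$ and $m(r)=S(r)^{-1}\int_{B_r}g_j$. By~\eqref{eq:comparison}, the sequence $(v_j)$ is bounded in $W^{2,p}$, hence in $L^\infty$. Moreover, for every admissible $r_0$ and every nonzero $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:deficit}
\limsup_{j\to\infty}\Big[J(v_j)-J(v)+\int_B(A_j)_+\Big(\kappa-\frac{d-1}{r}\Big)|\nabla\phi^*|\Big]\le\|D^2\phi\|_p^p-\int_Bg\phi^*-J(v).
\end{equation}
The right-hand side tends to $0$ as $\phi\to u$ in $W^{2,p}$. Therefore $J(v_j)\to J(v)$. By~\eqref{eq:holder}, this implies $\|D^2v_j\|_p\to1$ and $\int_Bgv_j\to p$, and then $\|D^2(v_j+v)\|_p\to2$. By uniform convexity, $v_j\to v$ in $W^{2,p}$. Passing to a subsequence, we may assume that $D^2v_j\to D^2v$ a.e.

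The function $v'$ is locally absolutely continuous on $(0,R]$, is negative somewhere, and vanishes at $R$. So there is $r_1<R$ at which the Hessians converge and $v''(r_1)>0$. Then $A_j(r_1)$ has a positive limit. As $A_j$ is nondecreasing, we get $A_j\ge c>0$ on $[r_1,R]$ for large $j$.

Suppose that $\Omega$ is not a ball up to a null set. By Lemma~\ref{lem:admissible}, some $r_0\in(r_1,R)$ is admissible. Fix $r_2\in(r_0,R)$. On $[r_2,R]$, the function $\kappa-(d-1)/r$ is bounded below by a positive constant. The left-hand side of~\eqref{eq:deficit} is thus at least $c'\phi^*(r_2)$, with $c'>0$ independent of $\phi$. When $\phi\to u$, we have $\phi^*\to u^*$ uniformly, and so $v(r_2)=0$. Hence $v\in W_0^{2,p}(B_{r_2})$, and $\Lambda_{p,q}(B_{r_2})\le\Lambda_{p,q}(B_R)$. This is impossible, since $\Lambda_{p,q}(B_r)=r^{d/p-d/q-2}\Lambda_{p,q}(B_1)$ and the exponent is negative.
\end{proof}

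\begin{proof}[Proof of Corollary~\ref{cor:plate}]
The first assertion is Theorem~\ref{thm:FK} with $p=2$. For the second, let $v$ be associated with $u$ by Theorem~\ref{thm:PS}. The Hardy--Littlewood inequality and the variational characterisation of $U$ give
\[
\int_\Omega fu=2\int_\Omega fu-\int_\Omega|\Delta u|^2\le2\int_Bf^*v-\int_B|\Delta v|^2\le\int_Bf^*U.\qedhere
\]
\end{proof}

\appendix
\section*{Appendix}

\begin{lemma}\label{lem:flow}
Let $u\in C_c^\infty(\R^d)$. Let $k\in L^1(\R^d)$ be nonnegative, with $\int_Ek\le\Per(E)$ for every bounded measurable $E$. There is a measurable function $e$, with $0\le e\le|\nabla u|$, such that
\begin{equation}\label{eq:flow1}
\int\Psi'(|u|)\,e\ge\int\Psi(|u|)\,k
\end{equation}
for every nondecreasing $\Psi\in C^1([0,\infty))$ with $\Psi(0)=0$, and
\begin{equation}\label{eq:flow2}
\int\varphi(|u|)\,\big|\nabla|\nabla u|\big|\ge\int\Big(-\varphi'(|u|)\,|\nabla u|+\varphi(|u|)\,k\Big)e
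\end{equation}
for every nonnegative nonincreasing $\varphi\in C^1([0,\infty))$.
\end{lemma}

\begin{proof}
By the coarea formula, $|\int kf|\le\int|\nabla f|$ for all $f\in C_c^\infty(\R^d)$. The Hahn--Banach theorem then provides a vector field $Z$ with $|Z|\le1$ and $\dv Z=k$ in the sense of distributions.

We construct $e$ from $Z$ alone, and we may assume that $Z$ is smooth with bounded derivatives. Indeed, in the general case, mollify $Z$. The divergences $k_j\ge0$ converge to $k$ in $L^1$, and a subsequence of the corresponding functions $e_j$ converges weakly-$*$ in $L^\infty$. Both inequalities pass to the limit.

Let $X_s$ be the flow of $Z$, and let
\[
\mathcal J_s(y):=\det DX_{-s}(y)=\exp\Big(-\int_0^sk(X_{-\sigma}y)\,d\sigma\Big).
\]
For any Borel function $f\ge0$, a change of variables gives
\begin{equation}\label{eq:occupation}
\int k(x)\int_0^\infty f(X_sx)\,ds\,dx=\int f(y)\int_0^\infty\big(-\partial_s\mathcal J_s(y)\big)\,ds\,dy\le\int f.
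\end{equation}

Define the running maximum
\[
\hat u(x):=\sup_{s\ge0}|u(X_sx)|\ge|u(x)|.
\]
It is lower semicontinuous. For every $x$, the function $s\mapsto\hat u(X_sx)$ is nonincreasing and Lipschitz, with constant $\|\nabla u\|_\infty$. Let $-e(x)$ be its derivative at $s=0$ when this exists, and put $e(x)=0$ otherwise. The derivative exists for almost every time on each orbit. By Fubini's theorem, it exists for almost every $x$.

If $\hat u(x)>|u(x)|$, then $\hat u(X_sx)$ is constant for $s$ near $0$, and $e(x)=0$. If $\hat u(x)=|u(x)|$, then $\hat u(X_sx)\ge|u(X_sx)|\ge\hat u(x)-s|\nabla u(x)|-o(s)$ as $s\to0^+$. Consequently,
\begin{equation}\label{eq:e}
0\le e\le|\nabla u|,\qquad\text{and}\qquad\hat u=|u|\ \text{ wherever }e>0.
\end{equation}

Apply~\eqref{eq:occupation} to $f=|u|$. For almost every $x$ with $k(x)>0$, the Lipschitz function $s\mapsto|u(X_sx)|$ is integrable on $(0,\infty)$. It therefore tends to $0$, and so does $\hat u(X_sx)$. For such $x$, by~\eqref{eq:e},
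\[
\Psi(|u(x)|)\le\Psi(\hat u(x))=\int_0^\infty\big(\Psi'(|u|)\,e\big)(X_sx)\,ds.
\]
Multiplying by $k(x)$, integrating and using~\eqref{eq:occupation} once more, we obtain~\eqref{eq:flow1}.

Finally, let $F:=\varphi(\hat u)|\nabla u|$. This function is bounded, has compact support, and is uniformly Lipschitz along the orbits. By dominated convergence, we may differentiate the identity $\int F(X_sx)\,dx=\int F\mathcal J_s$ at $s=0$. This gives
\[
\int\Big(-\varphi'(\hat u)\,e\,|\nabla u|+\varphi(\hat u)\,k\,|\nabla u|\Big)=-\int\varphi(\hat u)\,Z\cdot\nabla|\nabla u|\le\int\varphi(|u|)\,\big|\nabla|\nabla u|\big|.
\]
By~\eqref{eq:e}, we have $\varphi'(\hat u)e=\varphi'(|u|)e$ and $\varphi(\hat u)|\nabla u|\ge\varphi(\hat u)e=\varphi(|u|)e$. Inequality~\eqref{eq:flow2} follows.
\end{proof}

\begin{lemma}\label{lem:admissible}
If $\Omega$ is not a ball up to a null set, then every $r_0<R$ close enough to $R$ is admissible.
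\end{lemma}

\begin{proof}
Suppose that there are non-admissible radii $r_j\to R$, with weights $\kappa_j$ and sets $E_j$ violating the definition. By the isoperimetric inequality, a violation requires $|E_j\cap\Omega|>|B_{r_j}|$. Thus $|E_j\cap\Omega|\to|\Omega|$, while $\Per(E_j)\le\int_B\kappa_j\to S(R)$. The isoperimetric inequality now gives $\limsup|E_j|\le|\Omega|$, so that $E_j\to\Omega$ in measure. By lower semicontinuity, $\Per(\Omega)\le S(R)$. Hence $\Omega$ achieves equality in the isoperimetric inequality, and is a ball up to a null set.
\end{proof}

\begin{thebibliography}{DSZ26b}
\small
\bibitem[AFM22]{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, Minkowski inequalities via nonlinear potential theory, \emph{Arch. Ration. Mech. Anal.} 244 (2022), 51--85.
\bibitem[AB95]{AB} M. S. Ashbaugh and R. D. Benguria, On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions, \emph{Duke Math. J.} 78 (1995), 1--17.
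\bibitem[BL26a]{BL1} D. Bucur and R. S. Laugesen, Elliptic rearrangement for Poisson equations with mean-zero data, arXiv:2610.29783.
\bibitem[BL26b]{BL2} D. Bucur and R. S. Laugesen, Rayleigh's conjecture for vibrating plates: simpler planar proof and nonlinear extensions, arXiv:2610.29840.
\bibitem[Cia04]{cianchi} A. Cianchi, Symmetrization and second-order Sobolev inequalities, \emph{Ann. Mat. Pura Appl.} 183 (2004), 45--77.
\bibitem[DSZ26a]{DSZ45} G. Dai, Y. Sun and Y. Zhang, Rayleigh's conjecture for clamped plates in dimensions four and five, arXiv:2611.29957.
\bibitem[DSZ26b]{DSZ6} G. Dai, Y. Sun and Y. Zhang, Rayleigh's conjecture for clamped plates in dimensions six and higher, arXiv:2612.19965.
\bibitem[Ley26]{leylekian} R. Leylekian, Sharp Poincar\'e inequality for $W_0^{2,p}$, arXiv:2610.37433.
\bibitem[Mor26]{mortazavi} H. Mortazavi, Sharp Saint-Venant inequalities for clamped plates under tension and compression, arXiv:2612.50271.
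\bibitem[Nad95]{nadirashvili} N. S. Nadirashvili, Rayleigh's conjecture on the principal frequency of the clamped plate, \emph{Arch. Ration. Mech. Anal.} 129 (1995), 1--10.
\bibitem[Ryf70]{ryff} J. V. Ryff, Measure preserving transformations and rearrangements, \emph{J. Math. Anal. Appl.} 31 (1970), 449--458.
\bibitem[Str83]{strang} G. Strang, Maximal flow through a domain, \emph{Math. Programming} 26 (1983), 123--143.
\bibitem[Sur26]{suragan} D. Suragan, Rayleigh's conjecture in dimensions four and five, arXiv:2611.11250.
\bibitem[Tal76]{talenti76} G. Talenti, Elliptic equations and rearrangements, \emph{Ann. Scuola Norm. Sup. Pisa} 3 (1976), 697--718.
\bibitem[Tal81]{talenti81} G. Talenti, On the first eigenvalue of the clamped plate, \emph{Ann. Mat. Pura Appl.} 129 (1981), 265--280.
\bibitem[Tru97]{trudinger} N. S. Trudinger, On new isoperimetric inequalities and symmetrization, \emph{J. Reine Angew. Math.} 488 (1997), 203--220.
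\bibitem[Tso89]{tso} K. Tso, On symmetrization and Hessian equations, \emph{J. Analyse Math.} 52 (1989), 94--106.
\end{thebibliography}

\end{document}
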